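\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Main Corollary}
\theoremstyle{definition}
\newtheorem{dfntn}[theo]{Definition}
\newtheorem{ass}[theo]{Assumptions}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Pp}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\HH}{\mathbf H}
\newcommand{\End}{\mathcal End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ini}{in}

\title[Faltings' criterion in higher dimension]{Ulrich bundles and Faltings' semistability criterion in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

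\begin{document}

\begin{abstract}
By a theorem of Faltings, a vector bundle on a curve is semistable if and only if it is a tensor factor of an Ulrich bundle. We determine the tensor factors of Ulrich bundles for the multiples of a polarization $H$ on a smooth projective variety of any dimension, in any characteristic. In particular, for every slope-stable bundle $E$ and every $m\gg0$ there is a bundle $F$ such that $E\otimes F$ is Ulrich with respect to $mH$.

As consequences, we characterize the slope-stable bundles on a simply connected complex variety as the tensor factors of slope-stable Ulrich bundles, we prove a restriction theorem for all integral complete intersections of members of $|mH|$, and we construct Ulrich bundles on certain scrolls over bases of any dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $n$, and call a sheaf on $X$ \emph{acyclic} if all its cohomology groups vanish. When $n=1$, Faltings \cite{Fa} proved that a vector bundle $E$ is semistable if and only if $E\otimes F$ is acyclic for some non-zero vector bundle $F$. This criterion underlies the construction of moduli spaces of bundles on curves by theta functions.

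When $n\geqslant2$ a single vanishing no longer forces semistability, as the acyclic bundle $\Oc(-1)\oplus\Oc(-2)$ on $\Pp^2$ shows. The acyclicity of $n$ consecutive twists by a very ample divisor does force it. This is the condition which defines \emph{Ulrich bundles} (cf.\ \cite{ESW}, and Definition \ref{def:ulrich} and Theorem \ref{thm:ulrich} below). In this language Faltings' theorem says that the semistable bundles on a curve are exactly the tensor factors of Ulrich bundles. Given an ample divisor $H$ on $X$, one is thus led to the following problems:
\begin{itemize}
\item If $E$ is slope-stable with respect to $H$, is there a vector bundle $F$ such that $E\otimes F$ is Ulrich with respect to a multiple of $H$?
\item Which vector bundles $E$ have this property?
\end{itemize}

The closest earlier extension of Faltings' theorem is due to \'Alvarez-C\'onsul and King \cite{AK}. They attach to a Gieseker semistable sheaf, in any dimension, an orthogonal two-term complex. Such complexes detect semistability among pure sheaves of given regularity and Hilbert polynomial. Hein and Ploog \cite{HP} put these side conditions in homological form and treated slope-semistability as well. These results give orthogonality for one twist, while the problems above require it for $n$ twists at once.

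For $E=\Oc_X$ the first problem asks whether Ulrich bundles exist for some multiple of $H$. On surfaces they do, by Coskun and Huizenga \cite[Thm.\,1.2]{CoHu}. In positive characteristic, Pine \cite{Pi} has obtained Ulrich bundles on all smooth polarized surfaces and weakly Ulrich bundles in every dimension. Over $\mathbb C$ the passage to a multiple cannot be avoided, since Anghel \cite{An} and Lopez \cite{Lo} have found smooth embedded varieties of every dimension $n\geqslant2$ with no Ulrich bundle.

Here we solve both problems, for a prescribed factor $E$ of any rank.

\begin{mainthm}
Let $X$ be a smooth projective variety of dimension $n\geqslant2$ over an algebraically closed field, and let $H$ be an ample divisor on $X$.

\smallskip\noindent
(a) For a vector bundle $E$ on $X$ the following are equivalent:
\begin{itemize}
\item[(i)] for some $m$ with $mH$ very ample, there is a vector bundle $F\neq0$ such that $E\otimes F$ is Ulrich with respect to $mH$;
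\item[(ii)] such a bundle $F$ exists for every $m\gg0$;
\item[(iii)] $E$ is slope-semistable, it has a Jordan--H\"older filtration with locally free factors $E_1,\dots,E_l$, and there is a vector bundle $G\neq 0$ such that the polynomial $\chi(E_i\otimes G(tH))/\rk E_i$ does not depend on $i$.
\end{itemize}
In particular, every slope-stable vector bundle satisfies (ii).

\smallskip\noindent
(b) Let $E_1,\dots,E_n$ be slope-stable vector bundles and let $z_1,\dots,z_n$ be distinct integers. For every $m\gg0$ there is a vector bundle $F\ne0$ such that $E_j\otimes F(mz_jH)$ is acyclic for all $j=1,\dots,n$.
\end{mainthm}

This follows from Theorems \ref{thm:general} and \ref{thm:criterion}. On a curve, condition (iii) is just semistability, so that (a) becomes Faltings' criterion. In higher dimension the numerical part of (iii) cannot be dropped, and the number $n$ in (b) is the largest possible (cf.\ Remark \ref{rem:sharp}).

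\begin{maincor}
Let $X$ and $H$ be as above and let $E$ be a vector bundle on $X$.

\smallskip\noindent
(a) Assume that $X$ is complex and simply connected. Then $E$ is slope-stable if and only if $E\otimes F$ is a slope-stable Ulrich bundle with respect to $mH$ for some $F$ and $m$.

\smallskip\noindent
(b) If $E$ is slope-stable and $m\gg0$, then $E$ is slope-semistable on every integral, positive-dimensional complete intersection of members of $|mH|$, however singular.

\smallskip\noindent
(c) If $S^iE$ is slope-stable for $0<i<n/2$, then for $m\gg0$ the scroll $\Pp(E(mH))$ carries an Ulrich bundle with respect to its tautological polarization.
\end{maincor}

Our construction of $F$ uses two known ideas. The first is that direct images of line bundles under $(\Pp^1)^n\to\Pp^n$ have $n$ prescribed acyclic twists (Eisenbud--Schreyer \cite{ES}, cf.\ also \cite{Be}). The second is that orthogonal objects come from semi-invariants of semistable Kronecker modules \cite{AK}. We take for $F$ the direct image of the kernel of a general map of bundles on $X\times_{\Pp^n}(\Pp^1)^n$. Such maps form a vector space, so the $n$ vanishings can be checked one at a time. Each of them follows from the semistability of Kronecker modules made of cohomology groups whose degree can be anywhere between $0$ and $n-1$. The method of \cite{AK} applies to $H^0$, where a subspace generates a subsheaf. The main new step is Theorem \ref{thm:kronecker}, which proves semistability in all these degrees by means of an isoperimetric inequality for monomials.

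We give no effective bound for $m$, and we do not know whether simple connectedness is needed in Main Corollary (a).

Section \ref{S:prel} collects the results that we quote. Section \ref{S:lines} estimates the growth of subspaces of cohomology groups on $(\Pp^1)^n$ under multiplication, and Section \ref{S:stable} combines these estimates with stability on a curve. The Main Theorem is proved in Section \ref{S:main} and the Main Corollary in Section \ref{S:final}.

\subsection*{Notation and terminology}
The ground field $\Bbbk$ is algebraically closed, of any characteristic. Varieties are irreducible. A \emph{bundle} is a locally free sheaf of constant positive rank. \emph{Stable} and \emph{semistable} always refer to the slope $\mu$, and $\Pp(E)$ parametrizes rank-one quotients. We follow \cite{HL} for the basic theory of stability.

For $b\in\ZZ^n$ and $c\in\ZZ$ we put $b+c=(b_1+c,\dots,b_n+c)$, and on $(\Pp^1)^n$ we write $\Oc(c)$ for $\Oc(c,\dots,c)$. The standard basis of $\ZZ^n$ is $e_1,\dots,e_n$. Inequalities between vectors are meant coordinatewise. The \emph{density} of a subspace $\Sigma\subset U$ is $\dim\Sigma/\dim U$, and that of a subset $P$ of a finite set $B$ is $|P|/|B|$. If $\mathcal B$ is a space of linear maps, $\mathcal B\cdot\Sigma$ is the span of the images of $\Sigma$.

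\section{Preliminaries}\label{S:prel}

Throughout the paper $X$ is a smooth projective variety of dimension $n\geqslant 2$ and $H$ is an ample divisor on $X$.

\begin{dfntn}\label{def:ulrich}
A bundle $\mathcal U$ on $X$ is \emph{Ulrich} with respect to a very ample divisor $D$ if $\mathcal U(-jD)$ is acyclic for $1\leqslant j\leqslant n$.
\end{dfntn}

The Hilbert polynomial of such a bundle is determined by its roots:
\begin{equation}\label{eq:hilb}
\chi(\mathcal U(tD))=\rk(\mathcal U)\,D^n\binom{t+n}{n}.
\end{equation}

\begin{theo}[{\cite[Thm.\,2.9]{CH}}]\label{thm:ulrich}
An Ulrich bundle $\mathcal U$ is semistable. If $\mathcal U'\subsetneq\mathcal U$ is a non-zero subsheaf of the same slope with torsion-free quotient, then $\mathcal U'$ and $\mathcal U/\mathcal U'$ are Ulrich bundles.
\end{theo}

Stability will enter our construction only through the following case of the Mehta--Ramanathan theorem.

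\begin{theo}[{\cite[Thm.\,4.3]{MR}}]\label{thm:MR}
Let $D$ be very ample and let $E$ be a bundle which is stable with respect to $D$. For $l\gg0$, the restriction of $E$ to the curve cut out by $n-1$ general members of $|2^lD|$ is stable.
\end{theo}

The next statement combines King's criterion \cite{Ki} with the description of semi-invariants of quivers by determinants \cite{DW,SV}, in the case of the Kronecker quiver (see \cite{DM} for an effective version).

\begin{theo}\label{thm:semiinv}
Let $U,U'$ be vector spaces of the same finite dimension. Let $\mathcal B\subset\Hom(U,U')$ be a linear subspace such that $\dim(\mathcal B\cdot\Sigma)\geqslant\dim\Sigma$ for every subspace $\Sigma\subset U$. Then, for some $k\geqslant1$, the space $\mathcal B\otimes\Mat_k(\Bbbk)$ contains an isomorphism $U^{\oplus k}\to U'^{\oplus k}$.
\end{theo}

Set $Q=(\Pp^1)^n$. For $b\in\ZZ^n$ let $q(b)$ be the number of negative entries of $b$. For a coherent sheaf $V$ on $Q$ put
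\[
\HH(V,b)=H^{q(b)}(Q,V(b)).
\]
The following lemma and the results of Section \ref{S:lines} hold for any number $n\geqslant1$ of factors.

\begin{lemma}\label{lem:coh}
Let $V$ be a coherent sheaf on $Q$. If $\min|b_i|$ is large enough, then $H^l(V(b))=0$ for $l>q(b)$. If $V$ is locally free, the same holds for all $l\ne q(b)$, and
\[
\dim\HH(V,b)=\rk (V)\prod_i|b_i|\cdot\Big(1+O\big(1/\min|b_i|\big)\Big),
\]
with an implied constant depending only on $V$.
\end{lemma}

\begin{proof}
Choose an exact sequence $L_n\to\dots\to L_0\to V\to0$, where each $L_i$ is a direct sum of line bundles. If $\min|b_i|$ is large, the K\"unneth formula shows that $L_0(b),\dots,L_n(b)$ have cohomology only in degree $q(b)$. Since cohomology on $Q$ vanishes above degree $n$, dimension shifting gives the first claim. The second follows from the first, applied to $V^\vee$, by Serre duality. Hence $\dim\HH(V,b)=|\chi(V(b))|$. By Riemann--Roch, $\chi(V(b))$ is a polynomial of degree at most one in each $b_i$, in which $b_1\cdots b_n$ has coefficient $\rk V$.
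\end{proof}

\section{Multiplication maps on products of projective lines}\label{S:lines}

Let $y_i$ be the affine coordinate on the $i$-th factor of $Q$, and trivialize the line bundles $\Oc(b)$ on $\mathbb A^n$ in the usual way. For an integer $a\neq-1$ set
\[
I(a)=\{0,\dots,a\}\ \text{ if }a\geqslant0,\qquad I(a)=\{a+1,\dots,-1\}\ \text{ if }a\leqslant-2,
\]
so that $|I(a)|=|a+1|$. If no entry of $b$ equals $-1$, the \v Cech classes of the monomials $y^u$, with $u$ in the box
\[
B(b)=I(b_1)\times\dots\times I(b_n),
\]
form a basis of $\HH(\Oc,b)$.

Let $v\geqslant0$, and assume that $b_i+1$ and $b_i+v_i+1$ are non-zero and have the same sign for each $i$. We then call $(b,v)$ \emph{admissible}. For $0\leqslant w\leqslant v$ the section $y^w$ of $\Oc(v)$ defines a map $\HH(\Oc,b)\to\HH(\Oc,b+v)$. It sends $y^u$ to $y^{u+w}$ if $u+w\in B(b+v)$, and to zero otherwise. Accordingly, for $P\subset B(b)$ we set
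\[
P^v=\{u+w\ :\ u\in P,\ 0\leqslant w\leqslant v\}\cap B(b+v).
\]

\begin{dfntn}
Let $0<\gamma\leqslant1$. An admissible pair $(b,v)$ is \emph{$\gamma$-admissible} if $v_i\geqslant\gamma\max\{|b_i+1|,|b_i+v_i+1|\}$ for all $i$.
\end{dfntn}

This condition is unchanged when $b$ is replaced by $-b-v-2$.

\begin{lemma}\label{lem:shadow}
If $(b,v)$ is $\gamma$-admissible and $P\subset B(b)$ has density $x$, then $P^v\subset B(b+v)$ has density at least $x+\frac{\gamma}{2n}\,x(1-x)$.
\end{lemma}

\begin{proof}
Assume first that $n=1$, and put $L=|I(b)|$. We may suppose that $P$ is not empty. If $b\geqslant0$, then $|P^v|\geqslant|P|+v$. The density therefore grows by at least $(1-x)v/(L+v)\geqslant\frac\gamma2(1-x)$.

If $b\leqslant-2$, then $|I(b+v)|=L-v$. Let $S$ be the complement of $P^v$ in $I(b+v)$. If $S$ is empty there is nothing to prove. Otherwise $S-\{0,\dots,v\}$ is a subset of $I(b)\smallsetminus P$ with at least $|S|+v$ elements. Hence $|P^v|=L-v-|S|\geqslant|P|$, and $P^v$ has density at least $xL/(L-v)\geqslant(1+\gamma)x$.

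For general $n$, let $\nu_i$ be the average of $x_\ell(1-x_\ell)$ over the lines $\ell\subset B(b)$ parallel to $e_i$, where $x_\ell$ is the density of $P\cap\ell$ in $\ell$. The Efron--Stein inequality \cite[Thm.\,3.1]{BLM} bounds the variance of a function on a product of probability spaces by the sum of its mean variances along the coordinates. For the indicator function of $P$ it reads $x(1-x)\leqslant\sum\nu_i$. Choose $i$ with $\nu_i\geqslant x(1-x)/n$. The set $P^v$ is obtained by performing the one-dimensional operation on all lines parallel to $e_i$, and then in each other direction in turn. The first step raises the density by at least $\gamma\nu_i/2$, and the others do not lower it.
\end{proof}

To pass from subspaces to sets we use initial terms, as in Macaulay's study of Hilbert functions. Let $Z$ be a finite-dimensional vector space, let $\Sigma\subset\HH(\Oc,b)\otimes Z$ be a subspace and let $u\in B(b)$. Consider the elements of $\Sigma$ which involve no exponent lexicographically smaller than $u$. Their coefficients of $y^u$ form a subspace $\ini_u\Sigma\subset Z$. These subspaces are the graded pieces of a filtration of $\Sigma$, so
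\begin{equation}\label{eq:initial}
\dim\Sigma=\sum_{u\in B(b)}\dim\ini_u\Sigma .
\end{equation}

\begin{lemma}\label{lem:initial}
Let $(b,v)$ be admissible. Consider a map $Z\otimes\Oc\to Z'\otimes\Oc(v)$ of the form $y^w\theta(y)$, where $w\geqslant 0$ and $\theta$ is a matrix of polynomials. If $u\in B(b)$ and $u+w\in B(b+v)$, then
\[
\ini_{u+w}(y^w\theta\,\Sigma)\supset\theta(0)(\ini_u\Sigma).
\]
\end{lemma}

\begin{proof}
Apply the map to an element $y^u\otimes\zeta+(\text{larger exponents})$ of $\Sigma$. The lexicographic order is invariant under translations, and non-constant monomials of $\theta$ increase the exponent. So the result is $y^{u+w}\otimes\theta(0)\zeta+(\text{larger exponents})$.
\end{proof}

We can now treat subspaces of small dimension or codimension, for an arbitrary bundle.

\begin{prop}\label{prop:small}
Let $V$ be a bundle on $Q$, let $0<\gamma\leqslant1$ and put $\delta=1/(4\rk V)$. There is a constant $c=c(V,\gamma)$ with the following property. Let $(b,v)$ be $\gamma$-admissible, with all $|b_i|,|b_i+v_i|\geqslant c$. Let $\Sigma\subset\HH(V,b)$ and $\Sigma'\subset\HH(V,b+v)$ be subspaces of densities $\rho$ and $\rho'$ such that $H^0(\Oc(v))\cdot\Sigma\subset\Sigma'$. If $\rho\leqslant\delta$ or $\rho'\geqslant1-\delta$, then $\rho'\geqslant\rho$.
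\end{prop}

\begin{proof}
Suppose that $\rho\leqslant\delta$. Embed $V$ as a subbundle of some $\Oc(c_0)^{\oplus R}$. By Lemma \ref{lem:coh}, applied to the quotient, for $c$ large we may regard $\Sigma$ and $\Sigma'$ as subspaces of $\HH(\Oc,b+c_0)\otimes\Bbbk^R$ and $\HH(\Oc,b+v+c_0)\otimes\Bbbk^R$. The same lemma gives
\begin{align*}
x&:=\frac{\dim\Sigma}{|B(b+c_0)|}=\rho\,\rk (V)\,(1+O(1/c)),\\
x'&:=\frac{\dim\Sigma'}{|B(b+v+c_0)|}=\rho'\rk (V)\,(1+O(1/c)).
\end{align*}
For $c$ large we have $x\leqslant1/2$, and $(b+c_0,v)$ is $\gamma/2$-admissible.

For $l\geqslant1$ put $P_l=\{u:\dim\ini_u\Sigma\geqslant l\}$. By \eqref{eq:initial} the densities of the sets $P_l$ add up to $x$, so each is at most $1/2$. By Lemma \ref{lem:initial}, $\dim\ini_{u'}\Sigma'\geqslant l$ for all $u'\in P_l^v$. Hence $\dim\Sigma'\geqslant\sum|P_l^v|$, and Lemma \ref{lem:shadow} yields $x'\geqslant(1+\frac{\gamma}{8n})x$. For $c$ large this implies $\rho'\geqslant\rho$.

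Suppose now that $\rho'\geqslant1-\delta$. By Serre duality the annihilators of $\Sigma'$ and $\Sigma$ are subspaces
\[
\Sigma'^\perp\subset\HH(V^\vee,-b-v-2),\qquad\Sigma^\perp\subset\HH(V^\vee,-b-2)
\]
of densities $1-\rho'$ and $1-\rho$, and $H^0(\Oc(v))\cdot\Sigma'^\perp\subset\Sigma^\perp$. The first case, applied to $V^\vee$, gives $1-\rho\geqslant1-\rho'$.
\end{proof}

\section{Multiplication maps for stable bundles}\label{S:stable}

Subspaces of intermediate density are controlled by stability. We deal first with curves and then with finite covers of $Q$.

\subsection{Stable bundles on curves}
Let $C$ be a smooth projective curve of genus $g_C$, with a line bundle $\Oc_C(1)$ of degree $D>0$. Let $E$ be a stable bundle of rank $r$ on $C$, and let $G$ be any bundle of rank $r'$. For a subspace $Z\subset H^0(E\otimes G(s))$, let $E_Z\subset E$ be the image of $Z\otimes G^\vee(-s)\to E$, and put $r(Z)=\rk E_Z$. Part (i) below is a variant of the Le Potier--Simpson estimates (cf.\ \cite[\S4.4]{HL}).

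\begin{lemma}\label{lem:curve}
(i) For $s\gg0$, every subspace $Z\subset H^0(E\otimes G(s))$ has density at most $r(Z)/r$. The inequality is strict if $0<r(Z)<r$.

\noindent
(ii) There is a constant $c_1$ such that, for all $s$, $Z$ and $t$,
\[
\dim\big(H^0(\End(G)(t))\cdot Z\big)\geqslant r(Z)\,r'Dt-c_1 .
\]
\end{lemma}

\begin{proof}
(i) The cases $r(Z)=0$ and $r(Z)=r$ are clear. Fix $\mu_0>\mu_{\max}(G^\vee\otimes\omega_C)$. If $A$ is semistable of slope at least $\mu_0$, then $H^1(A\otimes G)=0$ by duality. A semistable bundle of smaller slope is contained in a twist of itself whose slope lies in $[\mu_0,\mu_0+1)$. So every semistable $A$ satisfies
\[
h^0(A\otimes G)\leqslant r'\rk (A)\big(\max\{\mu(A),\mu_0+1\}+\mu(G)+1-g_C\big).
\]
Take $s$ with $\mu(E(s))>\mu_0+1$. If $0<r(Z)<r$, the stability of $E$ implies that all Harder--Narasimhan factors of $E_Z(s)$ have slope less than $\mu(E(s))$. Summing over them we find
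\[
h^0(E_Z\otimes G(s))<r'\,r(Z)\big(\mu(E(s))+\mu(G)+1-g_C\big)=\frac{r(Z)}{r}\,h^0(E\otimes G(s)).
\]
Since $Z\subset H^0(E_Z\otimes G(s))$, the claim follows.

(ii) Fix $t_0$ such that $\End(G)(t_0)$ is globally generated. The map $Z\otimes\End(G)(t_0)\to E_Z\otimes G(s+t_0)$ is surjective. Hence $H^0(\End(G)(t_0))\cdot Z$ contains $r(Z)r'$ sections which are independent over the function field of $C$. Their products with $H^0(\Oc_C(t-t_0))$ span a space of dimension at least $r(Z)r'\big(D(t-t_0)+1-g_C\big)$.
\end{proof}

\subsection{Bundles on finite covers of $(\Pp^1)^n$}
Let $\ell_j\subset Q$ be the line on which $y_i=0$ for all $i\neq j$.

\begin{ass}\label{ass}
We are given a finite flat morphism of schemes $g:Y\to Q$ of degree $D$, an index $j$, and bundles $E$, $G$ on $Y$ of ranks $r$, $r'$. The scheme $C=g^{-1}(\ell_j)$ is a smooth irreducible curve, and $E|_C$ is stable.
\end{ass}

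For a sheaf $M$ on $Y$ we write $M(b)=M\otimes g^*\Oc(b)$. We put $\Oc_C(1)=\Oc_Y(e_j)|_C$ and $V=g_*(E\otimes G)$. Thus $V$ is a bundle of rank $rr'D$ on $Q$.

\begin{theo}\label{thm:kronecker}
Under Assumptions \ref{ass}, fix $\Lambda\geqslant3$. For every sufficiently large integer $s$ there is $N_0$ with the following property. Let $N\geqslant N_0$, and let $b,v\in\ZZ^n$ satisfy
\[
b_j=s,\qquad 3N\leqslant|b_i|\leqslant\Lambda N\ \ (i\ne j),\qquad N\leqslant v_i\leqslant2N\ \ (1\leqslant i\leqslant n).
\]
Let $\Sigma\subset\HH(V,b)$ be any subspace, of density $\rho$. Then the density $\rho'$ of
\[
\Sigma'=H^0(Y,\End(G)(v))\cdot\Sigma\ \subset\ \HH(V,b+v)
\]
satisfies $\rho'\geqslant\rho$.
\end{theo}

\begin{proof}
Put $\gamma=1/(\Lambda+3)$ and $\delta=1/(4\rk V)$. Let $p:Q\to T=(\Pp^1)^{n-1}$ forget the $j$-th coordinate, so that $\ell_j$ is the fibre over the origin. A bar over a vector will mean that its $j$-th entry is omitted.

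\smallskip\noindent
\textbf{Step 1: extreme densities.} Fix $s\geqslant c(V,\gamma)$ so large that Lemma \ref{lem:curve}(i) holds on $C$, and that $V(se_j)$ has no $H^1$ on any fibre of $p$. For $N>s$ the pair $(b,v)$ is $\gamma$-admissible. By Proposition \ref{prop:small} we may therefore assume that
\begin{equation}\label{eq:middle}
\rho>\delta\qquad\text{and}\qquad\rho'<1-\delta .
\end{equation}
From now on $N$ is large. Implied constants may depend on $s$, on $\Lambda$ and on the data in Assumptions \ref{ass}, but not on $N$, $b$, $v$ or $\Sigma$.

The sheaf $W=p_*(V(se_j))$ is a bundle on $T$. Its fibre at the origin is $W_0=H^0(C,E\otimes G(s))$, and $\HH(V,b)=\HH(W,\bar b)$. Choose an integer $c>0$, independent of $N$, so large that:
\begin{itemize}
\item there are maps $\beta:W_0\otimes\Oc_T(-c)\to W$ and $\beta':W\to W_0\otimes\Oc_T(c)$ which are the identity at the origin;
\item there is an embedding $\iota:V\to\Oc_Q(c)^{\oplus R}$ as a subbundle;
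\item $H^1(Q,\mathcal I_{\ell_j}\otimes g_*\End(G)(a))=0$ whenever all $a_i\geqslant c$.
\end{itemize}
The first two conditions follow from global generation, and the third from Lemma \ref{lem:coh}.

\smallskip\noindent
\textbf{Step 2: an upper bound for $\rho$.} Put $B=B(\bar b-c)$. We have $|B|\geqslant N^{n-1}$, and Lemma \ref{lem:coh} gives $\dim\HH(W,\bar b)=|B|\dim W_0+O(N^{n-2})$. Consider the induced map
\[
\beta:\HH(\Oc_T,\bar b-c)\otimes W_0\longrightarrow\HH(W,\bar b).
\]
By \eqref{eq:initial} and Lemma \ref{lem:initial}, applied to $\beta'\beta$, its rank is at least $|B\cap B(\bar b+c)|\dim W_0$. So its cokernel has dimension $O(N^{n-2})$, and $\Sigma_0=\beta^{-1}(\Sigma)$ satisfies $\dim\Sigma\leqslant\dim\Sigma_0+O(N^{n-2})$.

For $u\in B$ put $Z_u=\ini_u\Sigma_0\subset W_0$, and set
\[
P_l=\{u\in B:r(Z_u)\geqslant l\},\qquad 1\leqslant l\leqslant r.
\]
Let $x_1\geqslant\dots\geqslant x_r$ be the densities of these sets. Their mean $x=\frac1r\sum x_l$ is the average of $r(Z_u)/r$ over $B$. By Lemma \ref{lem:curve}(i), the density of $Z_u$ is at most $r(Z_u)/r$. If $u\in P_1\smallsetminus P_r$ the inequality is strict, so the difference is at least $\eta=1/(r\dim W_0)$. Thus \eqref{eq:initial} gives
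\begin{equation}\label{eq:upper}
\rho\leqslant x-\eta\,(x_1-x_r)+O(1/N).
\end{equation}

\smallskip\noindent
\textbf{Step 3: a lower bound for $\rho'$.} Let $v^\circ$ be the vector with $j$-th entry $v_j$ and all other entries $c$. By the choice of $c$, the restriction map
\begin{equation}\label{eq:restr}
H^0(Y,\End(G)(v^\circ))\longrightarrow H^0(C,\End(G)(v_j))
\end{equation}
is surjective. Put $Z'=H^0(\Pp^1,\Oc(s+v_j+c))^{\oplus R}$. An element $\psi$ of the source of \eqref{eq:restr} defines a map $V(se_j)\to V(se_j+v^\circ)$, and hence a map
\[
\theta_\psi=p_*(\iota\circ\psi)\circ\beta:\ W_0\otimes\Oc_T(-c)\longrightarrow Z'\otimes\Oc_T(2c).
\]
At the origin, $\theta_\psi$ is multiplication by $\psi|_C$, followed by the injection $H^0(C,E\otimes G(s+v_j))\to Z'$ induced by $\iota$.

Let $w\in\ZZ^{n-1}$ with $0\leqslant w\leqslant\bar v-c$. Then $y^w\psi$ is a section of $\End(G)(v)$. Therefore
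\[
y^w\theta_\psi\,\Sigma_0\ \subset\ \iota(\Sigma')\ \subset\ \HH(\Oc_T,\bar b+\bar v+c)\otimes Z'.
\]
Put $B'=B(\bar b+\bar v+c)$ and $P'_l=P_l^{\bar v-c}\cap B'$. Letting $\psi$ and $w$ vary, we obtain from Lemmas \ref{lem:initial} and \ref{lem:curve}(ii) that
\[
\dim\ini_{u'}\iota(\Sigma')\geqslant l\,r'Dv_j-c_1\qquad\text{for all }u'\in P'_l .
\]
The sets $P'_l$ are nested, so \eqref{eq:initial} gives
\[
\dim\Sigma'\geqslant r'Dv_j\sum_{l=1}^r|P'_l|-c_1|B'|.
\]
The pair $(\bar b-c,\bar v-c)$ is $\gamma/2$-admissible, and the boxes $B(\bar b+\bar v-2c)$ and $B'$ differ by $O(|B'|/N)$ points. Hence Lemma \ref{lem:shadow} shows that
\[
|P'_l|/|B'|\geqslant x_l+\frac{\gamma}{4n}\,x_l(1-x_l)-O(1/N).
\]
Finally, $\dim\HH(V,b+v)=rr'Dv_j|B'|(1+O(1/N))$ by Lemma \ref{lem:coh}. We conclude that
\begin{equation}\label{eq:lower}
\rho'\geqslant x+\frac{\gamma}{4nr}\,x_1(1-x_1)-O(1/N).
\end{equation}

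\smallskip\noindent
\textbf{Step 4: conclusion.} By \eqref{eq:middle}, \eqref{eq:upper} and \eqref{eq:lower}, we have $\delta/2\leqslant x\leqslant1-\delta/2$ for $N$ large. Hence
\[
\delta/4\leqslant x(1-x)\leqslant x_1(1-x_r)\leqslant x_1(1-x_1)+(x_1-x_r).
\]
Subtracting \eqref{eq:upper} from \eqref{eq:lower} we get
\[
\rho'-\rho\geqslant\frac\delta4\min\Big\{\eta,\frac{\gamma}{4nr}\Big\}-O(1/N),
\]
which is positive for $N$ large.
\end{proof}

\section{Ulrich bundles with a prescribed tensor factor}\label{S:main}

We return to the pair $(X,H)$. Main Theorem (b) is the case of the next result in which $G=\Oc_X$ and each set $\cS_j$ has one element.

\begin{theo}\label{thm:general}
Let $G$ be a bundle on $X$ and let $z_1,\dots,z_n$ be distinct integers. For each $j$, let $\cS_j$ be a non-empty finite set of stable bundles such that the polynomial $\chi(E\otimes G(tH))/\rk E$ is the same for all $E\in\cS_j$. Then for every $m\gg0$ there is a bundle $F$ such that $E\otimes F(mz_jH)$ is acyclic for all $j$ and all $E\in\cS_j$.
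\end{theo}

\begin{proof}
\textbf{Step 1: the cover.} By Theorem \ref{thm:MR} there are an integer $d$, with $dH$ very ample, and $n-1$ sections of $\Oc_X(dH)$ which cut out a smooth irreducible curve $C$ on which all the bundles in $\bigcup\cS_j$ are stable. Add two sections without common zero on $C$. We get a finite flat morphism $\pi:X\to\Pp^n$ with $\pi^*\Oc(1)=\Oc_X(dH)$, such that $C$ is the preimage of a line $L$.

Multiplication of $n$ binary linear forms defines a finite flat morphism $\sigma:Q\to\Pp^n$ with $\sigma^*\Oc(1)=\Oc(1,\dots,1)$. It maps $\ell_1,\dots,\ell_n$ isomorphically onto one and the same line. After a change of coordinates this line is $L$. Put $Y=X\times_{\Pp^n}Q$. The projections $f:Y\to X$ and $g:Y\to Q$ are finite and flat, and $f$ maps each $g^{-1}(\ell_j)$ isomorphically onto $C$. So Assumptions \ref{ass} hold for $f^*G$ and each of the finitely many bundles $f^*(E(\varepsilon H))$, with $E\in\cS_j$ and $0\leqslant\varepsilon<d$.

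\smallskip\noindent
\textbf{Step 2: the twists.} We shall choose integers $\lambda\geqslant3$, $s$ and $m$ in this order, each sufficiently large in terms of the previous ones. Write $mz_j=dw_j+\varepsilon_j$ with $0\leqslant\varepsilon_j<d$, and set
\[
N=\Big\lfloor\frac{m}{2\lambda d}\Big\rfloor,\qquad a=(s-w_1,\dots,s-w_n),\qquad v^\alpha=(N,\dots,N)+Ne_\alpha
\]
for $1\leqslant\alpha\leqslant n$. On $Y$ consider the bundles
\[
A_0=(f^*G)(a),\qquad A_\alpha=(f^*G)(a+v^\alpha).
\]
The vector $b^j=a+w_j$ has $j$-th entry $s$. Its other entries satisfy, for $m$ large,
\begin{equation}\label{eq:range}
\lambda N\leqslant|b^j_i|\leqslant\Lambda N,\qquad\text{where }\Lambda=3\lambda\max_{i,i'}|z_i-z_{i'}| .
\end{equation}
Note that $\Lambda$ does not depend on $s$ or $m$.

For $E\in\cS_j$ put
\[
V_{j,E}=g_*f^*(E\otimes G(\varepsilon_jH))=\sigma^*\pi_*(E\otimes G(\varepsilon_jH)).
\]
By the projection formula and Lemma \ref{lem:coh}, the tensor products of $f^*(E(mz_jH))$ with $A_0$ and with $A_\alpha$ have cohomology only in degree $q(b^j)$. Their cohomology groups in that degree are
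\[
U^0_{j,E}=\HH(V_{j,E},b^j),\qquad U^\alpha_{j,E}=\HH(V_{j,E},b^j+v^\alpha).
\]
We take $s$ and $m$ so large that Theorem \ref{thm:kronecker} applies to all the multiplication maps $\Hom(A_0,A_\alpha)\otimes U^0_{j,E}\to U^\alpha_{j,E}$.

\smallskip\noindent
\textbf{Step 3: the multiplicities.} We claim that there are positive integers $k_0,\dots,k_n$, with $k_0>k_1+\dots+k_n$, such that
\begin{equation}\label{eq:balance}
k_0\dim U^0_{j,E}=\sum_{\alpha=1}^nk_\alpha\dim U^\alpha_{j,E}\qquad\text{for all $j$ and all }E\in\cS_j .
\end{equation}
A class in the Grothendieck group of $\Pp^n$ is determined by its Hilbert polynomial. By hypothesis, the class $[V_{j,E}]/\rk E\in K_0(Q)\otimes\mathbb Q$ is therefore independent of $E\in\cS_j$. The dimensions in \eqref{eq:balance} are absolute values of Euler characteristics, so the numbers
\[
M_{j\alpha}=\frac sN\cdot\frac{\dim U^\alpha_{j,E}}{\dim U^0_{j,E}}
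\]
are also independent of $E\in\cS_j$. Lemma \ref{lem:coh} gives
\[
M_{j\alpha}=\frac{s+v^\alpha_j}{N}\ \prod_{i\neq j}\frac{|b^j_i+v^\alpha_i|}{|b^j_i|}\cdot\big(1+O(1/s)\big),
\]
with an implied constant independent of $\lambda$, $s$ and $m$. By \eqref{eq:range}, each factor of the product is within $2/\lambda$ of $1$. Taking $\lambda$, $s$ and $m$ large, we thus make $M=(M_{j\alpha})$ as close as we wish to the matrix with $2$ on the diagonal and $1$ elsewhere. That matrix is invertible, and it sends $\frac1{n+1}(1,\dots,1)$ to $(1,\dots,1)$. Hence the system $M\kappa=(1,\dots,1)$ has a rational solution with $0<\kappa_\alpha<1$ for all $\alpha$. Any positive integers with $k_\alpha/k_0=s\kappa_\alpha/N$ satisfy \eqref{eq:balance}, and $k_0>k_1+\dots+k_n$ as soon as $N>ns$.

\smallskip\noindent
\textbf{Step 4: the bundle $F$.} For $k\geqslant1$ consider the vector space
\[
\Phi_k=\Hom\Big(A_0^{\oplus kk_0},\ \bigoplus_{\alpha=1}^nA_\alpha^{\oplus kk_\alpha}\Big)=\Phi_1\otimes\Mat_k(\Bbbk).
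\]
Fix $j$ and $E\in\cS_j$, and drop them from the notation. The elements of $\Phi_1$ induce linear maps $(U^0)^{\oplus k_0}\to\bigoplus(U^\alpha)^{\oplus k_\alpha}$, between spaces of equal dimension. Let $\widetilde\Sigma$ be a subspace of the source. Let $\Sigma\subset U^0$ be the sum of its $k_0$ projections, and let $\rho$ be the density of $\Sigma$. Then $\widetilde\Sigma\subset\Sigma^{\oplus k_0}$ and
\[
\Phi_1\cdot\widetilde\Sigma=\bigoplus_\alpha\big(\Hom(A_0,A_\alpha)\cdot\Sigma\big)^{\oplus k_\alpha}.
\]
By Theorem \ref{thm:kronecker} and \eqref{eq:balance},
\[
\dim(\Phi_1\cdot\widetilde\Sigma)\geqslant\rho\sum_\alpha k_\alpha\dim U^\alpha=\rho\,k_0\dim U^0\geqslant\dim\widetilde\Sigma .
\]
So Theorem \ref{thm:semiinv} provides an integer $k$ and a map $\phi\in\Phi_k$ which induces an isomorphism in cohomology after tensoring with $f^*(E(mz_jH))$. This is an open condition on $\phi$. By taking direct sums, it can also be met for every multiple of $k$.

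There are finitely many pairs $(j,E)$. We can therefore choose $k\geqslant n$ such that a general $\phi\in\Phi_k$ meets this condition for all of them.

A general $\phi$ is moreover surjective. Indeed, the bundles $\mathcal Hom(A_0,A_\alpha)$ are globally generated for $N$ large, and the rank of the source of $\phi$ exceeds that of its target by at least $n$. The maps which fail to be surjective at a given point of $Y$ thus have codimension at least $n+1>\dim Y$ in $\Phi_k$.

Hence $K=\ker\phi$ is a bundle on $Y$. By the long exact sequence of cohomology, $f^*(E(mz_jH))\otimes K$ is acyclic for all $j$ and all $E\in\cS_j$. Since $f$ is finite and flat, $F=f_*K$ is a bundle on $X$, and the projection formula shows that it has the required property.
\end{proof}

\begin{theo}\label{thm:criterion}
Conditions (i), (ii) and (iii) in Main Theorem (a) are equivalent.
\end{theo}

\begin{proof}
Assume (iii). Apply Theorem \ref{thm:general} with $z_j=-j$ and $\cS_j=\{E_1,\dots,E_l\}$ for all $j$. For $m\gg0$ we get a bundle $F$ such that each $E_i\otimes F$ is Ulrich with respect to $mH$. Then so is their iterated extension $E\otimes F$. This proves (ii), which clearly implies (i).

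Assume (i). By Theorem \ref{thm:ulrich} the bundle $E\otimes F$ is semistable. So is $E$, since a destabilizing subsheaf $E'\subset E$ would give a destabilizing subsheaf $E'\otimes F$. Take a Jordan--H\"older filtration of $E$, with torsion-free stable factors $E_i$ of slope $\mu(E)$, and tensor it with $F$. Applying Theorem \ref{thm:ulrich} repeatedly, we see that each $E_i\otimes F$ is an Ulrich bundle. In particular $E_i$ is locally free. By \eqref{eq:hilb}, the polynomial $\chi(E_i\otimes F(tH))/\rk E_i$ does not depend on $i$. So (iii) holds with $G=F$.
\end{proof}

\begin{rem}\label{rem:sharp}
(i) Let $E_1$ be a stable bundle of rank $2$ on $\Pp^2$ with $c_1=0$ and $c_2=2$. Then $\chi(E_1\otimes G)/2=\chi(G)-\rk G$ for every bundle $G$. Hence the polystable bundle $E_1\oplus\Oc_{\Pp^2}$ is not a tensor factor of any Ulrich bundle, although both of its summands are.

\noindent
(ii) Main Theorem (b) fails for $n+1$ bundles, even when they are all equal, because the Hilbert polynomial of a bundle has degree $n$.
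\end{rem}

\section{Final remarks on stability, restrictions and scrolls}\label{S:final}

The following three propositions prove the three parts of the Main Corollary. For part (a), it is clear that $E$ is stable whenever $E\otimes F$ is, so only the converse needs a proof.

\begin{prop}
Let $X$ be complex and simply connected, and let $E$ be a stable bundle. For $m\gg0$, let $F$ have minimal rank among the bundles such that $E\otimes F$ is Ulrich with respect to $mH$. Then $E\otimes F$ is stable.
\end{prop}

\begin{proof}
Exchanging $E$ and $F$ in the proof of Theorem \ref{thm:criterion}, we see that $F$ is stable, by minimality. Fix a K\"ahler form $\omega$ in the class $H$. By \cite{UY}, $E$ and $F$ carry Hermite--Einstein metrics. Let $\Gamma$ be the closure of the holonomy group of $E\oplus F$ at a point $x$. It is compact, and it is connected because $X$ is simply connected. It acts irreducibly on $E_x$ and on $F_x$, since an invariant subspace defines a holomorphic direct summand.

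Decompose the Lie algebra of $\Gamma$ into its centre $\mathfrak z$ and its simple ideals $\mathfrak k_i$, $i\geqslant 1$. Decompose the curvature accordingly as $\Theta_0+\sum\Theta_i$. The mean curvature is central, so each $\Theta_i$ with $i\geqslant1$ is a primitive $(1,1)$-form. It is not identically zero, for otherwise the associated bundle with fibre $\mathfrak k_i$ would be flat and would have trivial holonomy. Let $B_i$ be the Killing form of $\mathfrak k_i$. By the Hodge--Riemann relations, the numbers
\[
\tau_i=\int_XB_i(\Theta_i\wedge\Theta_i)\wedge\omega^{n-2}
\]
are non-zero and all have the same sign.

Each irreducible summand $R$ of $E_x\otimes F_x$ defines a direct summand $\cE_R$ of $E\otimes F$, which is Ulrich. The centre $\mathfrak z$ acts on $E_x\otimes F_x$ by scalars, so $c_1(\cE_R)/\rk\cE_R$ is independent of $R$. By \eqref{eq:hilb} and Riemann--Roch, so is $\mathrm{ch}_2(\cE_R)H^{n-2}/\rk\cE_R$. Let $C_i(R)$ be the eigenvalue on $R$ of the Casimir operator of $\mathfrak k_i$. The ideals $\mathfrak z,\mathfrak k_1,\mathfrak k_2,\dots$ are mutually orthogonal for the trace form of $R$, and on $\mathfrak k_i$ this form equals $(C_i(R)\dim R/\dim\mathfrak k_i)B_i$. The Chern--Weil formula now shows that
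\[
\sum_{i\geqslant1} C_i(R)\,\tau_i/\dim\mathfrak k_i
\]
is independent of $R$.

Let $R_0$ be the summand whose highest weight is the sum of those of $E_x$ and $F_x$. The highest weight of any other summand $R$ is obtained from it by subtracting a non-zero sum of positive roots. Thus $C_i(R)\leqslant C_i(R_0)$ for all $i$, with strict inequality for some $i$, which is impossible. So $E_x\otimes F_x=R_0$. The Hermite--Einstein bundle $E\otimes F$ therefore has irreducible holonomy, and it is stable by the Kobayashi--L\"ubke theorem \cite[Ch.\,V,\,\S8]{Ko}.
\end{proof}

On an integral projective scheme of dimension $e\geqslant1$, we define the slope of a torsion-free sheaf as the ratio of the coefficients of $t^{e-1}$ and $t^e$ in its Hilbert polynomial. For normal divisors, the restriction theorems of Bogomolov and Langer \cite[Thm.\,5.2]{La} give stability, with effective bounds. The next statement allows any codimension and any singularities.

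\begin{prop}
Let $E$ be a stable bundle and let $m\gg0$. If $S\subset X$ is an integral complete intersection of members of $|mH|$, of dimension $e\geqslant1$, then $E|_S$ is semistable.
\end{prop}

\begin{proof}
Choose $F$ such that $E\otimes F$ is Ulrich with respect to $mH$. The Koszul complex of $S$ shows that $(E\otimes F)|_S(-jmH)$ is acyclic for $1\leqslant j\leqslant e$. By \cite[Prop.\,2.1]{ESW}, the direct image of $(E\otimes F)|_S$ under a finite linear projection to $\Pp^e$ is trivial. Hence $(E\otimes F)|_S$ is semistable. By Riemann--Roch on $X$, tensoring with $F$ changes the slopes of all non-zero torsion-free sheaves on $S$ by the same constant. So $E|_S$ is semistable too.
\end{proof}

Ulrich bundles on scrolls were obtained as twisted pull-backs from the base by Fania, Lelli-Chiesa and Pons-Llopis \cite[Thm.\,2.4]{FLP} and by Hochenegger \cite{Ho}. Over a base of dimension $n$ this method requires $n$ simultaneous vanishings, which Main Theorem (b) provides.

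\begin{prop}
Let $E$ be a bundle of rank $r$ such that $S^iE$ is stable for $0<i<n/2$. Let $\varphi:\Pp(E)\to X$ be the projection and let $\xi$ be the tautological divisor. For $m\gg0$, the variety $\Pp(E)$ carries an Ulrich bundle with respect to $\xi+m\varphi^*H$.
\end{prop}

\begin{proof}
Put $a=\lceil n/2\rceil$. For $1\leqslant j\leqslant n+r-1$, the complex $R\varphi_*\Oc((a-j)\xi)$ is, up to a shift, the sheaf
\[
E_j=\begin{cases}
S^{a-j}E,&\text{if }1\leqslant j\leqslant a,\\
0,&\text{if }a<j<a+r,\\
(S^{j-a-r}E\otimes\det E)^\vee,&\text{if }a+r\leqslant j\leqslant n+r-1.
\end{cases}
\]
Exactly $n$ of these sheaves are non-zero. They are stable, since all the exponents are less than $n/2$. By Main Theorem (b), for $m\gg0$ there is a bundle $F$ such that every $E_j\otimes F(-jmH)$ is acyclic. By the projection formula, $\varphi^*F\otimes\Oc(a\xi)$ is then Ulrich with respect to $\xi+m\varphi^*H$.
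\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} L. \'Alvarez-C\'onsul, A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007), 613--666.

\bibitem{An} C. Anghel, \emph{Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem}, arXiv:2609.02718.

\bibitem{Be} A. Beauville, \emph{An introduction to Ulrich bundles}, Eur. J. Math. 4 (2018), 26--36.

\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

\bibitem{CH} M. Casanellas, R. Hartshorne, F. Geiss, F.-O. Schreyer, \emph{Stable Ulrich bundles}, Internat. J. Math. 23 (2012), 1250083.

\bibitem{CoHu} I. Coskun, J. Huizenga, \emph{Brill--Noether problems, Ulrich bundles and the cohomology of moduli spaces of sheaves}, Mat. Contemp. 47 (2020), 21--72.

\bibitem{DM} H. Derksen, V. Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. 310 (2017), 44--63.

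\bibitem{DW} H. Derksen, J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000), 467--479.

\bibitem{ES} D. Eisenbud, F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009), 859--888.

\bibitem{ESW} D. Eisenbud, F.-O. Schreyer, \emph{Resultants and Chow forms via exterior syzygies}, with an appendix by J. Weyman, J. Amer. Math. Soc. 16 (2003), 537--579.

\bibitem{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993), 507--568.

\bibitem{FLP} M. L. Fania, M. Lelli-Chiesa, J. Pons-Llopis, \emph{Ulrich bundles on three dimensional scrolls}, Int. Math. Res. Not. (2021), arXiv:1808.00074.

\bibitem{HP} G. Hein, D. Ploog, \emph{Postnikov-stability versus semistability of sheaves}, Asian J. Math. 18 (2014), arXiv:0901.1554.

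\bibitem{Ho} A. Hochenegger, \emph{On Ulrich bundles on projective bundles}, arXiv:2006.16553.

\bibitem{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Ki} A. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. Oxford 45 (1994), 515--530.

\bibitem{Ko} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

\bibitem{Lo} A. F. Lopez, \emph{On the existence of smooth varieties of any dimension carrying no Ulrich bundles for some very ample line bundle}, arXiv:2609.06678.

\bibitem{MR} V. B. Mehta, A. Ramanathan, \emph{Restriction of stable sheaves and representations of the fundamental group}, Invent. Math. 77 (1984), 163--172.

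\bibitem{Pi} J. Pine, \emph{Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic}, arXiv:2610.28456.

\bibitem{SV} A. Schofield, M. Van den Bergh, \emph{Semi-invariants of quivers for arbitrary dimension vectors}, Indag. Math. 12 (2001), 125--138.

\bibitem{UY} K. Uhlenbeck, S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\end{thebibliography}

\end{document}
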